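\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmR}{Theorem R}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Example}[thm]{Example}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fb{\mathfrak{b}}
\def\cT{\mathcal{T}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\la{\lambda}
\def\bu{\mathbf{u}}
\def\bg{\mathbf{g}}
\DeclareMathOperator{\hgt}{ht}

\title{Folded paths, twin buildings and the tensor cone\\ of a Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

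\begin{document}
\maketitle

\begin{abstract}
For an arbitrary symmetrizable Kac--Moody algebra we determine the dominant weights $\la_1,\dots,\la_n,\nu$ such that $V(N\nu)$ occurs in $V(N\la_1)\otimes\cdots\otimes V(N\la_n)$ for some $N\geq1$. The answer consists of inequalities from Schubert calculus and a nondegeneracy condition, which is empty when two of the $\la_k$ have finite stabilizers. This settles a conjecture of Brown and Kumar, known before in finite and untwisted affine type. Their inequalities always define the closure of the tensor cone, and the conjecture in its original form holds exactly when every proper subdiagram is of finite type. The proof constructs Littelmann paths. An appendix uses convex functions on the twin building to shorten the list of inequalities.
\end{abstract}

\section*{Introduction}

Let $\fg$ be a symmetrizable Kac--Moody algebra over $\CC$ with simple roots $\alpha_i$, $i\in I$, and Weyl group $W$. Put $Q^+=\sum_i\RR_{\geq0}\alpha_i$. Fix coweights $x_i$ and a weight $\rho$ with $\alpha_j(x_i)=\delta_{ij}$ and $\rho(\alpha_i^\vee)=1$. We regard a subset $J\subseteq I$ as a subdiagram, and write $W^J$ for the set of shortest representatives of $W/W_J$. Fix $n\geq2$. The \emph{tensor cone} $\Gamma$ is the set of tuples $p=(\la_1,\dots,\la_n;\nu)$ of rational dominant weights such that
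$$
V(N\nu)\subseteq V(N\la_1)\otimes\cdots\otimes V(N\la_n)
$$
for some $N\geq1$ which makes all these weights integral.

Let $\sigma_w$, $w\in W$, be the Schubert basis of the cohomology of the flag variety. For $\bu=(u_1,\dots,u_n)$ write $\sigma_{u_1}\cdots\sigma_{u_n}=\sum_wc_{\bu}^w\sigma_w$. Call $(\bu,w)$ a \emph{Schubert tuple} if $c_{\bu}^{w'}\neq0$ for some $w'\leq w$, and put
$$
\beta_p(\bu,w)=u_1^{-1}\la_1+\cdots+u_n^{-1}\la_n-w^{-1}\nu .
$$
Consider the following two conditions on $p$.
\begin{enumerate}
\item[(I)] $\beta_p(\bu,w)\in Q^+$ for every Schubert tuple $(\bu,w)$.
\item[(N)] Suppose that $(\bu,w)$ is a Schubert tuple with entries in $W^J$ and that $\beta_p(\bu,w)$ has support exactly $J$. Then for each connected component $K$ of $J$ of infinite type, at least two of the weights $u_k^{-1}\la_k$ are not fixed by $W_K$.
\end{enumerate}
Condition (N) is automatic if two of the $\la_k$ have finite stabilizers in $W$. We prove three theorems, belonging to \textbf{R}epresentation theory, \textbf{G}eometry and \textbf{C}ombinatorics.

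\begin{thmR}
A tuple $p$ of rational dominant weights lies in $\Gamma$ if and only if it satisfies \textup{(I)} and \textup{(N)}.
\end{thmR}

\begin{thmG}
Let $p$ be a tuple of rational dominant weights such that $\sum_k\la_k-\nu$ lies in the span of the roots. Then \textup{(I)} holds if and only if
\begin{equation}\label{eq:BK}
\la_1(u_1x_i)+\cdots+\la_n(u_nx_i)\geq\nu(wx_i)
\end{equation}
for all $i\in I$ and $u_1,\dots,u_n,w\in W^{I\setminus\{i\}}$ such that
\begin{equation}\label{eq:movable}
c_{\bu}^w=1\qquad\text{and}\qquad\sum_k(\rho-u_k^{-1}\rho)(x_i)=(\rho-w^{-1}\rho)(x_i).
\end{equation}
\end{thmG}

Condition (\ref{eq:movable}) says that $\sigma_w$ has coefficient $1$ in the Belkale--Kumar product of the $\sigma_{u_k}$. The main step is the construction of a path. For $\la$ dominant, a \emph{$\la$-path} is a piecewise linear path of duration $1$, with rational break times, whose successive velocities are $w_1\la,\dots,w_m\la$ with $w_1\geq\cdots\geq w_m$. A \emph{path of type} $(\la_1,\dots,\la_n)$ is a $\la_1$-path followed by a $\la_2$-path, and so on. It is \emph{dominant} if it starts at $0$ and stays in the closed dominant chamber.

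\begin{thmC}
If a tuple $p$ of rational dominant weights satisfies \textup{(I)} and \textup{(N)}, then there is a dominant path of type $(\la_1,\dots,\la_n)$ ending at $\nu$.
\end{thmC}

Our starting point is the paper \cite{PR} of Parkinson and Ram, who decide which weights occur in a finite dimensional module by constructing a positively folded path with a prescribed end. Weight multiplicities are limits of tensor product multiplicities. In that limit (I) becomes the description of the weight polyhedron, and (N) becomes the nondegeneracy condition of \cite[Proposition~11.2]{Kac}.

In finite type, $\Gamma$ is the cone of Horn's eigenvalue problem. It was described by Klyachko \cite{Kly}, Belkale \cite{Bel}, Berenstein and Sjamaar \cite{BS}, Kapovich, Leeb and Millson \cite{KLM}, and Belkale and Kumar \cite{BK}. Brown and Kumar \cite{BrK} proved that (I) is necessary for every symmetrizable $\fg$. They conjectured that the inequalities of Theorem~$\mathbf G$ are sufficient whenever $I$ is connected and no $\la_k$ is fixed by $W$. Ressayre \cite{Res} proved this for two factors in untwisted affine type, and Kumar and Ressayre \cite{KR} showed in general that each of the inequalities defines a facet. To our knowledge sufficiency was open in indefinite type. Corollary~\ref{cor:main} says exactly when the conjecture holds as stated, and Theorem~$\mathbf R$ supplies the correction in the other cases. We obtain no bound on the dilation factor $N$.

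We follow Ressayre's plan: treat the faces by means of Levi subalgebras, move inwards along an imaginary root, and use convexity. In affine type this plan rests on the coset Virasoro algebra, on the finite dimensionality of proper Levi subalgebras, and on quadratic estimates for translations. None of these is available in indefinite type. We replace them by Proposition~\ref{prop:insert}, Lemma~\ref{lem:fold} and Lemma~\ref{lem:open}, all of which are proved with folded paths.

\section{Relations between the theorems}

We allow the Cartan subalgebra $\fh$ to be larger than minimal, asking only that the simple roots and the simple coroots be linearly independent and rational. Then each Levi subalgebra $\fg_J$ is again an algebra of the kind considered, with modules $V_J(\la)$ and tensor cone $\Gamma_J$. We use the standard fact that $\Gamma$ is closed under addition \cite{BrK,Res}. Thus it is a convex cone over $\QQ$. Both $\Gamma$ and the conditions (I), (N) are symmetric in the $\la_k$.

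\begin{prop}\label{prop:equiv}
A tuple $p$ of rational dominant weights lies in $\Gamma$ if and only if there is a dominant path of type $(\la_1,\dots,\la_n)$ ending at $\nu$. Theorem~$\mathbf C$ implies Theorem~$\mathbf R$, and all three theorems hold in finite type.
\end{prop}

\begin{proof}
\textbf{Paths and representations.} By Littelmann's rule \cite{Li}, $V(\kappa')$ occurs in $V(\kappa)\otimes V(\la)$ if and only if some Lakshmibai--Seshadri path of shape $\la$ runs from $\kappa$ to $\kappa'$ inside the dominant chamber. These paths are the $\la$-paths which satisfy integrality conditions of the form $t\,\xi(\gamma^\vee)\in\ZZ$, where $t$ is a break time and $(\xi,\gamma)$ runs along a maximal Bruhat chain between the two adjacent velocities. Every $\la$-path satisfies these finitely many conditions after a suitable dilation. Now iterate the rule. Note that the first piece of a dominant path is the segment $[0,\la_1]$.

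\smallskip\noindent
\textbf{Theorem $\mathbf C$ $\Longrightarrow$ Theorem $\mathbf R$.} It remains to know that (I) and (N) are necessary. This is Proposition~\ref{prop:nec}.

\smallskip\noindent
\textbf{Finite type.} Here $\Gamma$ is defined by the inequalities of Theorem~$\mathbf G$, by the theorem of Belkale and Kumar \cite{BK}. These inequalities are part of (I), and (I) holds on $\Gamma$.
\end{proof}

\section{Folded paths}

After recalling the geometry of the Weyl group we give two ways of making new paths from old ones. The first folds a path into the dominant chamber. The second imitates a step along an imaginary root in an arbitrarily short time.

\subsection{The geometry of the Tits cone}

The facts in this subsection are standard; see \cite[Chapters 3--6]{Kac} and \cite[Chapter~1]{Ku}. Let $C\subseteq\fh_\RR^*$ and $C^\vee\subseteq\fh_\RR$ be the closed dominant chambers. The \emph{Tits cone} $\cT=WC$ is convex. Each of its points is negative on only finitely many positive real coroots, so a segment in $\cT$ is a finite union of segments contained in chambers. The interior $\cT^\circ$ consists of the points of $\cT$ with finite stabilizer. A compact subset of $\cT^\circ$ meets finitely many chambers, and $\cT^\circ+\overline{\cT}\subseteq\cT^\circ$. The same holds for $WC^\vee$.

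Write $\eta\leq\eta'$ if $\eta'-\eta\in Q^+$, and let $\hgt$ be the sum of the coefficients of the simple roots. Let $(\,,)$ be the invariant pairing between weights and roots, so that $(\eta,\alpha_i)$ is a positive multiple of $\eta(\alpha_i^\vee)$.

Suppose that $I$ is connected of infinite type. Fix a combination $\delta_I$ of the simple roots, with positive integer coefficients, such that the numbers $\delta_I(\alpha_i^\vee)$ are all zero (\emph{affine} type) or all negative (\emph{indefinite} type). Then $w\delta_I\geq\delta_I$ for all $w$. A dominant weight not fixed by $W$ has an infinite orbit, and in affine type it has a finite stabilizer. In indefinite type,
\begin{equation}\label{eq:indef}
\text{$W$ fixes no nonzero element of $Q^+$ or of $\textstyle\sum_i\RR_{\geq0}\alpha_i^\vee$.}
\end{equation}

For $\mu\in C$ let $\succeq$ be the Bruhat order on $W\mu$. It is generated by the relations $\xi\succ s_\gamma\xi$, where $\gamma$ is a positive real root with $\xi(\gamma^\vee)<0$. It is directed, and $\xi\succeq\xi'$ implies $\xi\leq\xi'$. For $K\subseteq I$ the orbit $W_K\xi$ has a unique $K$-dominant element $\xi^K$. This is its least element for $\succeq$, and
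\begin{equation}\label{eq:proj}
\xi\succeq\xi'\quad\Longrightarrow\quad\xi^K\succeq\xi'^K .
\end{equation}

\subsection{Folding}

Suppose that a path changes its velocity from $\xi$ to $\xi'$ at a point $y$. Call this break \emph{outward} if $\xi'$ is obtained from $\xi$ by finitely many steps $\zeta\mapsto s_\gamma\zeta$, where $\gamma$ is a real root, of either sign, with
$$
\zeta(\gamma^\vee)<0\leq y(\gamma^\vee).
$$
This notion is $W$-invariant. If $y\in C$ and $\xi\succeq\xi'$, the break is outward. The next lemma is a version of the folding used by Kapovich and Millson \cite{KM}.

\begin{lemma}\label{lem:fold}
Let $\pi$ be a piecewise linear path starting at $0$, with rational break times, made of $n$ pieces of duration $1$. Suppose that the velocities of the $k$th piece lie in $W\la_k$ and that every break inside a piece is outward. Let $\pi^+(t)$ be the dominant conjugate of $\pi(t)$. Then $\pi^+$ is a dominant path of type $(\la_1,\dots,\la_n)$.
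\end{lemma}

\begin{proof}
The path $\pi$ lies in $\cT$. So $\pi^+$ is defined, is piecewise linear with rational break times, and has velocities in the correct orbits. Fix a time $t$ inside a piece. After applying an element of $W$ to $\pi$ we may assume that $y=\pi(t)$ is dominant, with stabilizer $W_K$. Let $\xi$ and $\xi'$ be the incoming and outgoing velocities of $\pi$, possibly equal. In a step $\zeta\mapsto s_\gamma\zeta$ as above, either $\gamma$ is positive and $\zeta\succ s_\gamma\zeta$, or $y(\gamma^\vee)=0$ and $s_\gamma\in W_K$. Hence $\xi^K\succeq\xi'^K$ by (\ref{eq:proj}).

The incoming velocity of $\pi^+$ lies in $W_K\xi$, so it is $\succeq\xi^K$. The outgoing velocity lies in $W_K\xi'$ and is $K$-dominant, because $\pi^+$ stays in $C$. So it equals $\xi'^K$.
\end{proof}

\begin{cor}\label{cor:levi}
Let $p$ be rational and dominant, and let $u_1,\dots,u_n,w\in W^J$. If the $J$-dominant tuple $\bar p=(u_1^{-1}\la_1,\dots,u_n^{-1}\la_n;w^{-1}\nu)$ lies in $\Gamma_J$, then $p\in\Gamma$.
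\end{cor}

\begin{proof}
Proposition~\ref{prop:equiv} for $\fg_J$ gives a path ending at $w^{-1}\nu$ whose breaks inside the pieces are outward. Fold it.
\end{proof}

\subsection{Imaginary steps}

Let $I$ be connected and indefinite, and let $\mu\in C$ be a weight not fixed by $W$. For $\eta\in W\mu\setminus\{\mu\}$ put
$$
\cL_\eta=\text{the closure of }\Big\{\frac{\mu-\xi}{\hgt(\mu-\xi)}\ \Big|\ \xi\succeq\eta\Big\},\qquad\text{and}\qquad\cL=\bigcap_\eta\cL_\eta .
$$
Thus $\cL$ consists of the directions which can be approximated arbitrarily high in the Bruhat order. As $\eta$ increases the heights tend to infinity, so $-\cL\subseteq\overline{\cT}$. Compare the limit roots of \cite[\S5.8]{Kac} and \cite{DHR}.

\begin{lemma}\label{lem:limit}
With this notation the following hold.
\begin{enumerate}
\item[(a)] For $z\in W$ and $\eta\in W\mu$ there is $\eta'\in W\mu$ such that $\xi\succeq\eta'$ implies $z\xi\succeq\eta$.
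\item[(b)] The set $\RR_{>0}\cL$ is $W$-stable. The convex cone it generates contains $W\delta_I$ in its interior, relative to the span of the roots.
\item[(c)] If $\la\in C$ is not fixed by $W$, there is $\ell\in\cL$ such that $\la-a\ell\in\cT^\circ$ for all $a>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $I$ is connected, we need only consider those $\eta$ for which $\mu-\eta$ has support $I$. Let $H$ be the closed convex hull of $\{\xi\mid\xi\succeq\eta\}$. We claim that
\begin{equation}\label{eq:hull}
\kappa\in C\text{ and }\kappa\leq\eta\quad\Longrightarrow\quad\kappa\in H .
\end{equation}
The argument is modelled on \cite[Proposition~11.2]{Kac}. If $y\in H$ and $y(\alpha_i^\vee)>0$ then $[y,s_iy]\subseteq H$. Indeed, in a convex combination of the $\xi$ we may replace each $\xi$ with $\xi(\alpha_i^\vee)>0$ by $s_i\xi\succ\xi$, and the general case follows by a limit.

Choose $y$ in the nonempty compact set $H\cap(\kappa+Q^+)$ so that $\gamma=y-\kappa$ has least height. Then $y(\alpha_i^\vee)\leq0$ for $i$ in the support of $\gamma$. Hence $\gamma(\alpha_i^\vee)\leq0$ for all $i\in I$, and
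$$
0\geq(y,\gamma)=(\mu,\gamma)-(\mu-y,\gamma).
$$
As $\mu-y\geq\mu-\eta$ has support $I$, this forces $(\alpha_i,\gamma)=0$ for all $i$. So $\gamma=0$ by (\ref{eq:indef}), proving (\ref{eq:hull}).

(a) It suffices to treat $z=s_i$. Apply (\ref{eq:hull}) to the strictly dominant weight $\mu-N\delta_I$ with $N$ large. We find $\eta'\succeq\eta$ with $\eta'(\alpha_i^\vee)>0$. If $\xi\succeq\eta'$ then $s_i\xi\succeq\eta'$ by (\ref{eq:proj}).

(b) Stability follows from (a). For $\delta$ near $\delta_I$ in the span of the roots, (\ref{eq:hull}) applies to $\mu-N\delta$ with $N$ large. So $\delta$ lies in the convex cone generated by $\cL_\eta$, for every $\eta$. The $\cL_\eta$ form a directed family of compact sets, so by Carath\'eodory's theorem $\delta$ lies in the cone generated by $\cL$.

(c) We first show that, given nonzero linear forms $f_1,\dots,f_m$ on the span of the roots, infinitely many real roots lie in none of their kernels.

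For two forms $f,f'$ there is at least one such root. To see this, take a shortest path $k_0,\dots,k_d$ in the diagram with $f(\alpha_{k_0})\neq0\neq f'(\alpha_{k_d})$, and use $s_{k_d}\cdots s_{k_1}\alpha_{k_0}$. Now use induction on $m$, starting from $m=0$. Let $\gamma_1,\gamma_2,\dots$ be distinct positive real roots outside the kernels of $f_1,\dots,f_{m-1}$, chosen so that $\gamma_j/\hgt\gamma_j$ has a limit $\gamma_\infty$. By (\ref{eq:indef}) and the case of two forms, there is a real root $\alpha$ with $(\alpha,\gamma_\infty)\neq0\neq f_m(\alpha)$. For large $j$ the reflections in $\alpha$ and $\gamma_j$ generate an infinite group. The plane spanned by $\alpha$ and $\gamma_j$ then contains infinitely many pairwise nonproportional real roots, and none of $f_1,\dots,f_m$ vanishes on it. This completes the induction.

Choose $y\in-\RR_{>0}\cL$ so that the smallest face $E$ of $\overline{\cT}$ containing $\la+y$ has the largest possible dimension. Then $E$ is the smallest face containing $\la$ and $y$, and we must show that $E=\overline{\cT}$. If not, some nonzero $x\in\fh_\RR$ is nonnegative on $\cT$ and vanishes on $E$. By (\ref{eq:indef}), neither $x$ nor $y$ is fixed by $W$. So there is a real root $\gamma$ with $\la(\gamma^\vee)>0$, $y(\gamma^\vee)\neq0$ and $\gamma(x)\neq0$. Evaluating $x$ on $s_\gamma\la$ gives $\gamma(x)<0$. Evaluating it on $s_\gamma y$ then gives $y(\gamma^\vee)>0$ and $(s_\gamma y)(x)>0$. For small $\epsilon>0$,
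$$
\la+s_\gamma y=\epsilon y+(1-\epsilon)s_\gamma y+\big(\la-\epsilon\,y(\gamma^\vee)\gamma\big),
$$
and the last term lies in $[\la,s_\gamma\la]$. So the smallest face containing $\la+s_\gamma y$ contains $\la$, $y$ and $s_\gamma y$. It is strictly larger than $E$, a contradiction.
\end{proof}

\begin{prop}\label{prop:insert}
Let $I$ be connected of infinite type, and let $\la_1,\dots,\la_n$ be rational and dominant, with $\la_1$ and $\mu=\la_2$ not fixed by $W$. Let $\bar\mu$ be the average of $\mu$ over a finite subgroup $W_J$. Let $\theta\neq0$ be a nonnegative rational combination of elements of $W\delta_I$. Suppose that a path of type $(\la_2,\dots,\la_n)$ runs from $\la_1-\theta$ to $\nu$ inside $C$. Then there are arbitrarily small rational $\tau>0$ such that
$$
(\la_1,(1+\tau)\la_2,\la_3,\dots,\la_n;\ \nu+\tau\bar\mu)\in\Gamma .
$$
\end{prop}

\begin{proof}
The weight $\bar\mu$ is dominant and $\bar\mu\leq\mu$. Let $\xi_0\in W\mu$ be the first velocity of the given path. We shall find $\xi_1,\dots,\xi_m\in W\mu$ and rational $\tau_j\geq0$ such that
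\begin{equation}\label{eq:theta}
\sum_{j=1}^m\tau_j(\bar\mu-\xi_j)=\theta ,
\end{equation}
with all the heights $\hgt(\bar\mu-\xi_j)$ as large as we please. Then $\tau=\sum\tau_j$ is as small as we please.

Form a new path as follows. Go straight from $0$ to $\la_1$, then make the steps $\tau_m\xi_m,\dots,\tau_1\xi_1$ in this order, arriving at $\la_1-\theta+\tau\bar\mu$. Then follow the given path translated by $\tau\bar\mu$, which stays in $C$. The part with velocities in $W\mu$ now lasts for time $1+\tau$, and we rescale it to duration $1$. By Lemma~\ref{lem:fold} it is enough to make the breaks at the ends of the new steps outward.

If $\tau\leq1$, any partial sum of the $\tau_j\xi_j$ lies in the compact set
$$
D=\overline{\cT}\cap\{t\mu-\gamma\mid0\leq t\leq1,\ 0\leq\gamma\leq\theta+\mu-\bar\mu\}.
$$
Before choosing the $\xi_j$ we shall name a compact set $D_0\subseteq\cT^\circ$, and the ends of the new steps will lie in $D_0+D$. The set $Z$ of those $z\in W$ for which $z(D_0+D)$ meets $C$ is finite. So the breaks are outward provided that
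\begin{equation}\label{eq:super}
z\xi_j\succeq z\xi_{j-1}\qquad\text{for all }z\in Z\text{ and }1\leq j\leq m .
\end{equation}

\emph{Affine type.} Take $D_0=\{\la_1\}$. Proper parabolic subgroups are finite, so every sufficiently long reduced word contains any given word as a subword. Hence, given $\xi_{j-1}$, all but finitely many $\xi_j$ satisfy (\ref{eq:super}). The translations $t_h\in W$ act by $t_h\mu\equiv\mu+kh$ modulo $\RR\delta_I$, where $k>0$ is the level of $\mu$. Choose $h_1,\dots,h_m$ in the translation lattice whose nonnegative combinations fill the span of the roots modulo $\RR\delta_I$. Put $\xi_j=t_{N_jh_j}\mu$, with $N_1,N_2,\dots$ chosen successively large. Then some positive rational combination of the $\bar\mu-\xi_j$ is a multiple of $\delta_I$. It has positive height, so it can be scaled to give (\ref{eq:theta}).

\emph{Indefinite type.} By Lemma~\ref{lem:limit}(b),(c) there are $\ell_1,\dots,\ell_m\in\cL$ and $a>0$ such that $\la_1-a\ell_m\in\cT^\circ$ and $\theta-a\ell_m$ is interior to the cone generated by $\ell_1,\dots,\ell_{m-1}$. Let $D_0$ be a small closed ball about $\la_1-a\ell_m$. By Lemma~\ref{lem:limit}(a) we can choose $\xi_1,\dots,\xi_m$ successively so that (\ref{eq:super}) holds, $\bar\mu-\xi_j$ has large height, and its direction is as close to $\ell_j$ as we wish. Choose a rational $\tau_m$ with $\tau_m(\bar\mu-\xi_m)$ close to $a\ell_m$. Then $\la_1+\tau_m\xi_m\in D_0$, and (\ref{eq:theta}) has a nonnegative rational solution $\tau_1,\dots,\tau_{m-1}$.
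\end{proof}

\section{Proof of Theorem $\mathbf C$}

We need only the following properties of Schubert tuples. They are proved in Appendix~\ref{app:positions}. For the third, compare \cite{Ri}.

\begin{lemma}\label{lem:schubert}
Let $(\bu,w)$ be a Schubert tuple and let $J\subseteq I$.
\begin{enumerate}
\item[(a)] We have $u_k\leq w$ and $\sum_k\ell(u_k)\leq\ell(w)$. Deleting some of the $u_k$ leaves a Schubert tuple.
\item[(b)] Replacing each entry by its representative in $W^J$ gives a Schubert tuple.
\item[(c)] If the entries lie in $W^J$ and $(\bu',w')$ is a Schubert tuple for $\fg_J$, then the entrywise product $(\bu\bu',ww')$ is a Schubert tuple.
\end{enumerate}
\end{lemma}

Let $\cV$ be the real vector space of tuples for which $\sum_k\la_k-\nu$ lies in the span of the roots. Call $p\in\cV$ \emph{strict} if $\beta_p(\bu,w)(x_i)>0$ for all Schubert tuples and all $i$. These are infinitely many conditions, so the next lemma needs proof. We prove it by folding a ray in the space of coweights.

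\begin{lemma}\label{lem:open}
Let $I$ be connected of infinite type, and let $p\in\cV$ be dominant and strict. Suppose that either
\begin{enumerate}
\item[(a)] $\la_1$ and $\la_2$ have finite stabilizers, or
\item[(b)] $p$ is rational and $I$ is indefinite.
\end{enumerate}
Then all tuples in some neighbourhood of $p$ in $\cV$ are strict.
\end{lemma}

\begin{proof}
Fix $i$. By Lemma~\ref{lem:schubert}(b) it is enough to consider Schubert tuples with entries in $W^{I\setminus\{i\}}$. Put
$$
\phi=\beta_p(\bu,w)(x_i),\qquad r=\rho(x_i-wx_i),\qquad m=\ell(w).
$$
Since $u_k\leq w$, the vectors $u_kx_i$ and $wx_i$ have norm $O(1+r)$, and there are finitely many tuples for each $m$. So it suffices to show that $\phi/r$ is bounded away from $0$ for large $m$.

\emph{Step 1: a convex function.} Fix a very general $x_0\in\fh_\RR$ with all $\alpha_j(x_0)\geq1$, and put $v=wx_i/r$. The ray $x_0+tv$, $t\geq0$, crosses the walls of $m$ distinct positive roots $\gamma_1,\dots,\gamma_m$, at times $0=t_0<t_1<\cdots<t_m$. This gives a reduced word $w=s_{i_1}\cdots s_{i_m}$, with prefixes $w_j$, such that $\gamma_j=w_{j-1}\alpha_{i_j}$ and the ray lies in $w_jC^\vee$ for $t_j\leq t\leq t_{j+1}$. Here $t_{m+1}=\infty$.

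Put $u_{k,m}=u_k$, and let $u_{k,j-1}$ be the shorter of $u_{k,j}$ and $u_{k,j}s_{i_j}$. By Lemma~\ref{lem:schubert}, each $(\bu_j,w_j)=(u_{1,j},\dots,u_{n,j},w_j)$ is a Schubert tuple, and $u_{k,0}=1$. Say that $k$ \emph{folds} at $j$ if $u_{k,j}=u_{k,j-1}$. The weights $\la_{k,j}=w_ju_{k,j}^{-1}\la_k$ satisfy $\la_{k,j}=\la_{k,j-1}-a_{k,j}\gamma_j$, where $a_{k,j}=0$ if $k$ does not fold at $j$, and otherwise
$$
a_{k,j}=\la_{k,j-1}(\gamma_j^\vee)=\la_k(u_{k,j}\alpha_{i_j}^\vee)\geq0 .
$$
Put $a_j=\sum_ka_{k,j}$ and $\beta_j=w_j\beta_p(\bu_j,w_j)=\sum_k\la_{k,j}-\nu$, so that $\beta_j=\beta_{j-1}-a_j\gamma_j$. Define $f(t)=\beta_j(x_0+tv)$ for $t_j\leq t\leq t_{j+1}$. Then $f$ is continuous, nonnegative and convex. For every $j$ its last slope is
\begin{equation}\label{eq:slope}
\phi/r=\beta_m(v)=\beta_j(v)+\sum_{l>j}a_l\,|\gamma_l(v)| .
\end{equation}

\emph{Step 2: there is $M$, independent of the tuple, such that $\beta_M(v)\geq1/t_M$ when $m\geq M$.}

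Assume (a). In the first $j$ steps, $k$ folds $j-\ell(u_{k,j})$ times. Since $\ell(u_{1,j})+\ell(u_{2,j})\leq j$, one of $k=1,2$ folds at least $j/2$ times. Let $b$ bound the number of positive real roots orthogonal to a conjugate of $\la_1$ or $\la_2$. A fold with $a_{k,l}=0$ leaves $\la_{k,l}$ unchanged and has $\gamma_l$ orthogonal to it. So among any $b+1$ consecutive folds of $k$, one has $a_{k,l}\neq0$. Such a number is at least the smallest nonzero value $a$ of $\la_1$ or $\la_2$ on a simple coroot. Therefore
\begin{equation}\label{eq:count}
\#\{l\leq j\mid a_l\geq a\}\geq\lfloor j/(2b+2)\rfloor .
\end{equation}
Hence $\beta_M(x_0)=\beta_0(x_0)-\sum_{l\leq M}a_l\gamma_l(x_0)\leq-1$ for a suitable $M$. The claim follows from $f(t_M)\geq0$.

Assume (b). The coefficients of the $\beta_p(\bu_j,w_j)$ are positive and have a common denominator. So $\beta_p(\bu_j,w_j)\geq\epsilon\delta_I$ for a fixed $\epsilon>0$. As $w_j\delta_I$ is nonnegative on $v$,
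$$
f(t_j)\geq\epsilon\,(w_j\delta_I)(x_0+t_jv)\geq\epsilon\,(w_j\delta_I)(x_0)\geq\epsilon j .
$$
Thus $f(t_M)\geq f(0)+1$ for a suitable $M$. The claim follows from convexity.

\emph{Step 3: affine type.} Here (a) holds. By (\ref{eq:slope}) and Step~2, $\phi\geq\sum_{l>M}a_l|\gamma_l(wx_i)|$. The real roots form finitely many classes modulo $\ZZ\delta_I$, and $\delta_I(wx_i)>0$. So the positive integers $|\gamma_l(wx_i)|$ take each value a bounded number of times. By (\ref{eq:count}), $\phi$ is at least a fixed positive multiple of $m^2$ for large $m$. On the other hand $r=O(m^2)$, since $t_hx_i$ is quadratic in $h$.

\emph{Step 4: indefinite type.} Suppose that $\phi/r\to0$ along a sequence of tuples with $m\to\infty$, and hence $r\to\infty$. Pass to a subsequence along which the $(\bu_j,w_j)$ with $j\leq M$ are constant, $v$ has a limit $v_\infty$, and $t_1,\dots,t_M$ have limits in $[0,\infty]$. Then $-v_\infty$ is a nonzero nonnegative combination of simple coroots. By (\ref{eq:slope}) and Step~2, $t_M\to\infty$.

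Let $j<M$ be the last index for which $t_j$ stays bounded. Then $x_0+tv_\infty\in w_jC^\vee$ for all large $t$, so $w_j^{-1}v_\infty\in C^\vee$. By (\ref{eq:slope}), $\beta_j(v_\infty)\leq0$. But all coefficients of $w_j^{-1}\beta_j$ are positive, so every root vanishes on $v_\infty$. This contradicts (\ref{eq:indef}).
\end{proof}

\begin{proof}[Proof of Theorem $\mathbf C$]
We show that $p\in\Gamma$ by induction on $|I|$, for all $n$ at once. Finite type is covered by Proposition~\ref{prop:equiv}.

Suppose that $I$ is disconnected, and write $\sum_k\la_k-\nu=\sum_K\beta_K$ according to its components. Each tuple $(\la_1,\dots,\la_n;\sum_k\la_k-\beta_K)$ satisfies (I) and (N) for $\fg_K$, so it has a $K$-dominant path, with velocities $w_K(t)\la_k$ say. The path with velocities $(\prod_Kw_K(t))\la_k$ is dominant and ends at $\nu$. From now on $I$ is connected of infinite type.

\smallskip\noindent\textbf{Tuples which are not strict.} Suppose that $\beta_p(\bu,w)(x_i)=0$, and put $J=I\setminus\{i\}$. By Lemma~\ref{lem:schubert}(b) we may assume that the entries lie in $W^J$. Let $\bar p$ be as in Corollary~\ref{cor:levi}. If $(\bu',w')$ is a Schubert tuple for $\fg_J$, then
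$$
\beta_{\bar p}(\bu',w')=\beta_p(\bu\bu',ww'),
$$
and this vanishes on $x_i$. If $J'\subseteq J$ and the entries of $(\bu',w')$ lie in $W^{J'}$, so do those of the product. By Lemma~\ref{lem:schubert}(c), $\bar p$ therefore satisfies (I) and (N) for $\fg_J$. So $\bar p\in\Gamma_J$ by induction, and $p\in\Gamma$ by Corollary~\ref{cor:levi}.

\smallskip\noindent\textbf{Strict tuples: a reduction.} Now $\beta=\sum_k\la_k-\nu$ has support $I$. By (N) we may assume that $\la_1$ and $\la_2$ are not fixed by $W$. If two of the weights have finite stabilizers, we take these as $\la_1,\la_2$.

The set $J=\{j\mid\nu(\alpha_j^\vee)=0\}$ is of finite type. For if $K\subseteq J$ were connected of infinite type, then
$$
0=(\nu,\delta_K)=\sum_k(\la_k,\delta_K)-(\beta,\delta_K).
$$
Since $(\alpha_i,\delta_K)\leq0$ for all $i\in I$, all the $(\alpha_i,\delta_K)$ and $(\la_k,\delta_K)$ would vanish. Then $K=I$ and $\la_1$ would be fixed by $W$.

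Let $\cF$ be the rational vector space of those $p'=(\la_1',\dots,\la_n';\nu')\in\cV$ in which each entry vanishes on every simple coroot on which the corresponding entry of $p$ vanishes. Lemma~\ref{lem:open} applies to $p$. So $p$ has an open neighbourhood $\cN$ in $\cV$ consisting of strict tuples. We shrink $\cN$ so that the members of $\cN\cap\cF$ are dominant and have the same stabilizers as $p$. We shall prove:
\begin{enumerate}
\item[$(*)$] For each $p'\in\cN\cap\cF$ there is $\theta$ as in Proposition~\ref{prop:insert}, and a path of type $(\la_2',\dots,\la_n')$ from $\la_1'-\theta$ to $\nu'$ inside $C$.
\end{enumerate}
Granting $(*)$, apply Proposition~\ref{prop:insert} with this $J$. The tuples it produces lie in $\cF$, so $\cN\cap\cF$ lies in the closure of $\Gamma\cap\cF$. Take a simplex with vertices in $\cN\cap\cF$ which has $p$ in its interior relative to $\cF$, and move the vertices slightly into $\Gamma\cap\cF$. Convexity gives $p\in\Gamma$.

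\smallskip\noindent\textbf{Strict tuples with two finite stabilizers.} For these we use a further, descending, induction on $|J|$. Let $\delta$ be the average of $\delta_I$ over $W_J$. Then $\delta\geq\delta_I$, and $-\delta$ is dominant and fixed by $W_J$. Let $a>0$ be the largest real number such that
$$
p''=(\la_1',\dots,\la_n';\nu'+a\delta)
$$
is dominant and satisfies (I). It exists because these conditions are closed and (I) bounds $a$. By Lemma~\ref{lem:open}(a), either $p''$ is not strict, or $\nu'+a\delta$ vanishes on a simple coroot outside $J$. In both cases $a$ solves a nontrivial rational linear equation, so it is rational. As (N) is automatic for $p''$, we get $p''\in\Gamma$, either from the case already treated or by the descending induction. Take a dominant path for $p''$, remove its first piece, and translate the rest by the dominant weight $-a\delta$. This proves $(*)$ with $\theta=a\delta$.

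The theorem is now proved for $I$ and every $n$ when two of the weights have finite stabilizers. In particular the affine case is complete.

\smallskip\noindent\textbf{The remaining strict tuples.} Here $I$ is indefinite. Put $\kappa=-\epsilon\delta_I$, a strictly dominant weight, where the rational number $\epsilon>0$ is so small that $(\la_1',\dots,\la_n';\nu'-2\kappa)\in\cN$. If $z\leq w$ then $z^{-1}\kappa\geq w^{-1}\kappa$. So by Lemma~\ref{lem:schubert}(a) the tuple
$$
(\la_1',\kappa,\kappa,\la_2',\dots,\la_n';\nu')
$$
satisfies (I). Two of its weights have trivial stabilizers, so it has a dominant path. The two $\kappa$-pieces have total displacement $-\theta$, where $\theta$ is a nonzero nonnegative rational combination of elements of $W\delta_I$. The part of the path after them proves $(*)$.
\end{proof}

We end with some consequences. Part (c) is the saturated form of Kostant's conjecture on $V(\rho)\otimes V(\rho)$ and of a variant of it. The deduction is the one used in finite and affine type in \cite{CKM,JK}; see also \cite{BJ}. Some families of components for general $\fg$, with no dilation, are constructed in \cite{BP}.

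\begin{cor}\label{cor:main}
Consider rational dominant tuples in $\cV$.
\begin{enumerate}
\item[(a)] The inequalities of Theorem~$\mathbf G$ define the closure of $\Gamma$. They characterise membership of $\Gamma$ when two of the $\la_k$ have finite stabilizers.
\item[(b)] Let $I$ be connected. The same inequalities characterise membership of $\Gamma$ for all tuples in which no $\la_k$ is fixed by $W$ if and only if every proper subdiagram of $I$ is of finite type.
\item[(c)] Let $a\geq b\geq1$ be integers and let $\eta$ be a weight of $V(b\rho)$ with $a\rho+\eta$ dominant. Then $(a\rho,b\rho;a\rho+\eta)\in\Gamma$. Moreover $(\rho,\rho;\nu)\in\Gamma$ for every rational dominant $\nu\leq2\rho$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The second statement follows from Theorems $\mathbf R$ and $\mathbf G$. For the first, add a small multiple of $(\rho,\dots,\rho;n\rho)\in\Gamma$.

(b) If all proper subdiagrams are of finite type, apply (a). Otherwise take a connected $K\subsetneq I$ of infinite type, and a fundamental weight $\omega$ for a vertex outside $K$. The dominant tuple
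$$
p=(\rho,\omega,\dots,\omega;\ \rho+(n-1)\omega-\delta_K)
$$
violates (N) at the trivial Schubert tuple, so $p\notin\Gamma$. Now replace $\la_2$ by $\omega+\epsilon\rho$. Apply Proposition~\ref{prop:insert} to $\fg_K$, with $\theta=\delta_K$, $J=\emptyset$ and a path made of straight pieces, and then apply Corollary~\ref{cor:levi}. This shows that $p$ is a limit of points of $\Gamma$, so it satisfies the inequalities.

(c) Under (\ref{eq:movable}), the left side of (\ref{eq:BK}) minus the right side equals
$$
(a-b)(u_1^{-1}\rho-w^{-1}\rho)(x_i)+(b\rho-w^{-1}\eta)(x_i).
$$
This is nonnegative as soon as $w^{-1}\eta\leq b\rho$, which proves the first statement. For the second, put $\beta=2\rho-\nu$. We need $w^{-1}(\rho-\beta)\leq\rho$ on the polyhedron defined by $\beta\in Q^+$ and $\beta(\alpha_j^\vee)\leq2$ for all $j$. At a vertex, $\beta(\alpha_j^\vee)=2$ on the support $K$ of $\beta$. So $K$ is of finite type and $\rho-\beta=w_K\rho$, where $w_K$ is the longest element of $W_K$. On the recession cone $-\beta$ is dominant, so $w^{-1}\beta\geq0$. The inequality follows.
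\end{proof}

\begin{Example}
Let $\fg$ be the hyperbolic algebra with Cartan matrix
$$
\begin{pmatrix}2&-2&0\\-2&2&-1\\0&-1&2\end{pmatrix},
$$
and let $\omega$ be the third fundamental weight. The multiples of $\omega$ are the only dominant weights with infinite stabilizer. So if neither $\la_1$ nor $\la_2$ is such a multiple, the inequalities alone decide membership of $\Gamma$. The tuple $(\rho,\omega;\rho+\omega-\alpha_1-\alpha_2)$ satisfies all the inequalities. It is not in $\Gamma$, because the affine subalgebra on the first two vertices acts on the highest weight vector of $V(N\omega)$ by scalars.
\end{Example}

\appendix
\section{Schubert tuples and twin buildings}

\subsection{Positions}\label{app:positions}

Let $G$ be the minimal Kac--Moody group of $\fg$, with opposite Borel subgroups $B$ and $B^-$ (see \cite{Ku}). The sets $G/B$ and $G/B^-$ are the chambers of the two halves of its twin building. Fix $\bg=(g_1,\dots,g_n)\in G^n$. A chamber $hB$ has \emph{position} $(\bu,w)$ if $h\in BwB$ and $h\in g_kB^-u_kB$ for all $k$. Let $X_w$ be the Schubert variety of $w$, let $X^u=\bigcup_{u'\geq u}B^-u'B/B$, and put
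$$
Y_{\bg}(\bu,w)=X_w\cap g_1X^{u_1}\cap\cdots\cap g_nX^{u_n}.
$$
The group $B$ acts on $X_w$ through a connected algebraic group, and each translate of $X^u$ represents $\sigma_u$. We use the following standard consequences of this and of Kleiman's transversality theorem; see \cite{KN,BrK,Res}.
\begin{enumerate}
\item[(K1)] If $(\bu,w)$ is a Schubert tuple then $Y_{\bg}(\bu,w)\neq\emptyset$ for all $\bg$. Otherwise it is empty for generic $\bg\in B^n$.
\item[(K2)] Suppose that, for some $\bg$, the set $Y_{\bg}(\bu,w)$ is a single chamber, of position $(\bu,w)$. If the tangent space of $X_w$ there maps isomorphically onto the sum of the normal spaces of the $g_kX^{u_k}$, then $c_{\bu}^w=1$.
\end{enumerate}

Let $P_J$ be a standard parabolic subgroup, with Levi factor $L_J$ and Borel subgroups $B_J,B_J^-$ of $L_J$. A fibre of $G/B\to G/P_J$ is a copy of $L_J/B_J$. An element of $W^J$ conjugates $B_J$ into $B$ and $B_J^-$ into $B^-$. Hence the positions of the chambers in one fibre have the form
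\begin{equation}\label{eq:fibre}
(\tilde\bu\bu',\tilde ww'),
\end{equation}
where $(\tilde\bu,\tilde w)$ has entries in $W^J$ and depends only on the fibre, and $(\bu',w')$ is the position in $L_J/B_J$ relative to suitable $l_1,\dots,l_n\in L_J$.

\begin{proof}[Proof of Lemma~\ref{lem:schubert}]
In (a), the relation $u_k\leq w$ follows from (K1) with all $g_k=1$. The rest of (a) is clear from the definition. For (b) and (c), fix any $\bg$ and take a fibre which meets $Y_{\bg}(\bu,w)$. In (\ref{eq:fibre}), $\tilde u_k$ is at least the representative of $u_k$ in $W^J$, and $\tilde w$ is at most the representative of $w$. For (b), take the chamber of the fibre with $w'=1$. For (c), take a chamber of the fibre given by (K1) for $L_J$. In each case the required intersection is nonempty for all $\bg$, and (K1) applies.
\end{proof}

\subsection{Necessity}

For $\la$ dominant and integral, let $v_\la$ be a highest weight vector of $V(\la)$ and let $v_\la^*$ be a lowest weight vector of the restricted dual $V(\la)^\vee$. If $hB$ has position $(\bu,w)$ then
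\begin{equation}\label{eq:lowest}
h^{-1}g_kv_{\la}^*\in\CC^\times B\,\dot u_k^{-1}v_{\la}^*\qquad\text{and}\qquad h^{-1}v_\nu\in\CC^\times B\,\dot w^{-1}v_\nu .
\end{equation}
So the least weights occurring in these vectors are $-u_k^{-1}\la$ and $w^{-1}\nu$. The first half of the next proof is the Hilbert--Mumford argument of \cite{BrK}.

\begin{prop}\label{prop:nec}
Every $p\in\Gamma$ satisfies \textup{(I)} and \textup{(N)}.
\end{prop}

\begin{proof}
After a dilation there is a nonzero invariant linear form $\Psi$ on $\bigotimes_kV(\la_k)^\vee\otimes V(\nu)$. The orbit of $v_{\la_k}^*$ spans $V(\la_k)^\vee$, so we can choose $\bg$ with
$$
\Psi(g_1v_{\la_1}^*\otimes\cdots\otimes g_nv_{\la_n}^*\otimes v_\nu)\neq0 .
$$
Let $(\bu,w)$ be a Schubert tuple, and let $hB\in Y_{\bg}(\bu,w)$ have position $(\hat\bu,\hat w)$. Apply $h^{-1}$ to the displayed vector. By (\ref{eq:lowest}), the weights in its factors are at least
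$$
-\hat u_k^{-1}\la_k\geq-u_k^{-1}\la_k\qquad\text{and}\qquad\hat w^{-1}\nu\geq w^{-1}\nu .
$$
As $\Psi$ is supported in weight zero, $\beta_p(\bu,w)\in Q^+$.

Suppose now that the entries lie in $W^J$ and that $\beta_p(\bu,w)$ has support $J$. Only those components of the factors contribute to $\Psi$ whose weights differ from $-u_k^{-1}\la_k$ and $w^{-1}\nu$ by sums of roots of $\fg_J$. Following a Bruhat chain from $u_k$ to $\hat u_k$, we deduce that $\hat u_k^{-1}\la_k\in W_Ju_k^{-1}\la_k$. Likewise $\hat w^{-1}\nu\in W_Jw^{-1}\nu$. By (\ref{eq:lowest}) the contributing components lie in the $\fg_J$-modules generated by the extremal vectors. These are $V_J(u_k^{-1}\la_k)^\vee$ and $V_J(w^{-1}\nu)$. Hence $V_J(w^{-1}\nu)$ occurs in $\bigotimes_kV_J(u_k^{-1}\la_k)$.

Let $K$ be a component of $J$, and suppose that $W_K$ fixes all but at most one of the $u_k^{-1}\la_k$. Then $[\fg_K,\fg_K]$ acts trivially on all but at most one factor. So no $\alpha_j$ with $j\in K$ occurs in $\beta_p(\bu,w)$, a contradiction.
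\end{proof}

\subsection{Proof of Theorem $\mathbf G$}

Let $p$ be a real dominant tuple, and fix $\bg$ and $h\in G$. Define a function $F$ on $WC^\vee$ by
$$
F(zx)=\beta_p(\text{position of }h\dot zB)(x)\qquad(z\in W,\ x\in C^\vee).
$$
It is well defined and convex. Indeed, if $p$ is integral then by (\ref{eq:lowest}) $F(x)$ is the maximum of $-\eta(x)$ over the weights $\eta$ occurring in $h^{-1}(g_1v^*_{\la_1}\otimes\cdots\otimes v_\nu)$. The general case follows by linearity in $p$. This is the analogue of the slope function of \cite{KLM}. Its convexity replaces the uniqueness of the maximal destabilizing parabolic subgroup used in \cite{Bel,BK}.

\begin{proof}[Proof of Theorem $\mathbf G$]
Both conditions split over the components of $I$, so we may assume that $I$ is connected of infinite type. Suppose that a dominant $p_1\in\cV$ violates (I). We must find a violated inequality which satisfies (\ref{eq:movable}).

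The tuples $(\rho,\dots,\rho;n\rho)$ and $(\rho,\dots,\rho;n\rho-\alpha_j)$, $j\in I$, lie in $\Gamma$ by Corollary~\ref{cor:levi}. No form $p\mapsto\beta_p(\bu,w)(x_i)$ vanishes on all of them. So their average is strict, and its entries are strictly dominant. By Lemma~\ref{lem:open} the same is true of every nearby $p_0\in\cV$. The kernels of these forms are countably many hyperplanes. Choose $p_0$ so that no point of the segment $[p_0,p_1)$ lies on two of them. Let $p$ be the last point of the segment which satisfies (I). Its entries are strictly dominant, so by Lemma~\ref{lem:open} it is not strict. Thus
$$
\beta_p(\bu,w)(x_i)=0
$$
for some $i$ and some Schubert tuple with entries in $W^J$, where $J=I\setminus\{i\}$. The corresponding inequality fails at $p_1$. We show that it satisfies (\ref{eq:movable}).

If $(\bu',w')$ is a Schubert tuple for $\fg_J$, then $\beta_p(\bu\bu',ww')$ vanishes on $x_i$. Its other coefficients define different hyperplanes of $\cV$, so
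\begin{equation}\label{eq:stable}
\beta_p(\bu\bu',ww')(x_j)>0\qquad\text{for all }j\in J .
\end{equation}
By (K1), choose $l_1,\dots,l_n\in B_J$ so that every position $(\bu',w')$ with $\ell(w')\leq2\ell(w)$ which occurs in $L_J/B_J$ is a Schubert tuple. Put $g_k=\dot wl_k\dot u_k^{-1}$. For $l\in L_J$, the chamber $\dot wlB$ has position $(\bu\bu',ww')$, where $(\bu',w')$ is the position of $lB_J$. In particular $\dot wB$ has position $(\bu,w)$.

\emph{The set $Y_{\bg}(\bu,w)$ contains no other chamber.} Let $h_1B$ belong to it. Then $h_1B=\dot wb\dot w'\dot zB$, where $b\in B$, $w'\in W_J$, $z$ is shortest in $W_Jz$, and $\ell(w'z)\leq2\ell(w)$. Form the function $F$ for $h=\dot wb\dot w'$. The position of $hB$ is $(\bu\bu',ww')$ for a Schubert tuple $(\bu',w')$. We have $F(x_i)=0$, and $F(zx_i)\leq0$ because $h_1B\in Y_{\bg}(\bu,w)$.

For small $\epsilon>0$ the point $x=(1-\epsilon)x_i+\epsilon zx_i$ lies in $C^\vee$, and $F(x)\leq0$ by convexity. By (\ref{eq:stable}), $\alpha_j(zx_i)=0$ for all $j\in J$. Infinitely many positive real roots involve $\alpha_i$, and only finitely many are negative on $zx_i$. So $\alpha_i(zx_i)\geq0$. Thus $zx_i$ is dominant, which gives $z=1$. Finally $ww'\leq w$ gives $w'=1$, so $h_1B=\dot wB$.

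\emph{The intersection is transverse.} Translate by $\dot w^{-1}$, and put $\fb_k^-=\mathrm{Ad}(l_k\dot u_k^{-1})\fb^-$. The map in (K2) becomes
$$
\bigoplus_{\alpha>0,\ w\alpha<0}\fg_{-\alpha}\ \longrightarrow\ \bigoplus_k\ \fg/(\fb+\fb_k^-).
$$
It commutes with $\mathrm{ad}\,x_i$, whose eigenvalues are negative on the source and nonnegative on $\fb$. So an eigenvector $e$ in the kernel lies in every $\fb_k^-$. By (\ref{eq:lowest}), all the chambers $\dot w\exp(te)B$, $t\in\CC$, would then have position $(\bu,w)$, which we have just excluded. The map is therefore injective. Since $\sum_k\ell(u_k)\leq\ell(w)$, it is bijective. Now (K2) gives $c_{\bu}^w=1$, and comparing the traces of $x_i$ on the two sides gives the second equation in (\ref{eq:movable}).
\end{proof}

\end{document}
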